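\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\E}{\mathbf{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ALL}{\mathsf{ALL}}
\newcommand{\TRIBES}{\mathsf{TRIBES}}

\begin{document}

\title{Tribes and the square-root barrier in\\ number-on-the-forehead communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Disjointness and Tribes have linear randomized communication complexity for two
players. For three players in the number-on-the-forehead (NOF) model, the
published lower bounds stop at about $\sqrt n$. The discrepancy method cannot go
further, since both functions have quantum protocols of that cost.

We pass this barrier for Tribes, for any constant number of rounds. For every
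$r$ there is an $\epsilon>0$ such that $r$-round randomized three-party NOF
protocols for Tribes, with $n$ clauses of width $O(\log n)$, need
$n^{1/2+\epsilon}$ bits. The bound follows from a weak direct-sum theorem for
the conjunction of many copies of generalized inner product. The proof first
replaces the transcripts of a protocol by pseudorandom cylinder intersections.
It then turns these into a polynomial whose degree is polynomially smaller than
the communication cost. Finally, we discuss the two cases that remain open:
constant width, which is disjointness, and an unrestricted number of rounds.

\bigbreak\noindent{\bf Keywords:}
communication complexity, number-on-the-forehead, Tribes, direct sum, polynomial method.
\end{abstract}

\section{Introduction}
The number-on-the-forehead (NOF) model of Chandra, Furst and Lipton \cite{cfl}
is closely tied to circuit complexity and proof complexity, and few methods are
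available for proving lower bounds in it. The standard test case is
disjointness. Polynomial randomized lower bounds for it were obtained in
\cite{ls,ca}, and Sherstov \cite{she} raised them to $\Omega(\sqrt n)$ for any
fixed number of players. The deterministic complexity is linear \cite{ry}, but no
randomized lower bound above $\sqrt n$ is known for general protocols.

There is a reason for stopping at $\sqrt n$. These proofs rest on the discrepancy
estimates of Babai, Nisan and Szegedy \cite{bns}. Discrepancy, even in its
generalized form, also bounds quantum communication \cite{lss}, and disjointness
has quantum protocols of cost $O(\sqrt n\log n)$ \cite{bcw}. The published
arguments for restricted interaction do not go further. For three players they
give $\Omega(\sqrt n)$ for one-way protocols (Wigderson, see \cite{bhk,vw}), and
$\Omega(n^{1/3})$ when the first player speaks only once \cite{bpsw}.

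A different approach was opened by Kelley, Lovett and Meka \cite{klm}, following
\cite{km}. They decomposed cylinder intersections into pseudorandom parts and
proved a nondeterministic lower bound of $\Omega(n^{1/3})$ for a function that is
easy with randomness. Kelley and Lyu \cite{kl} improved this to
$\Omega(\sqrt n)$. Wang, Wu and Yang \cite{wwy} used such decompositions to prove
a randomized lower bound of about $n^{1/32}$, with unrestricted interaction, for
a partial function of logarithmic quantum complexity. None of these three bounds
exceeds the square root of the input length.

For two players, information theory gives linear bounds both for disjointness
\cite{bjks} and for Tribes \cite{jks}. In each case a direct-sum theorem reduces
the problem to a single small function. Lee, Leonardos, Saks and Wang \cite{llsw}
asked whether this plan can be carried out in the NOF model. They handled the
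small function by means of Hellinger volume, and identified the direct-sum step
as the obstacle. The other coordinates supply each pair of players with
randomness hidden from the third, and with it the players can conceal what they
do on any one coordinate.

In this work we prove a weak direct-sum theorem that passes the square-root
barrier for three players and a bounded number of rounds. Its main consequence
concerns the function
\[\TRIBES_{n,w}(x,y,z)=\bigwedge_{i=1}^n\bigvee_{j=1}^w(x_{ij}\wedge y_{ij}\wedge z_{ij}).\]
We show (Theorem~\ref{thm.tribes}) that for every fixed $r$, and a suitable width
$w=O(\log n)$, every $r$-round randomized protocol for $\TRIBES_{n,w}$ communicates
at least
\[n^{1/2+5^{-r-2}}\]
bits. All three players may speak, repeatedly and in any order. The quantum
complexity of this function, and hence any bound from discrepancy, is at most
$\sqrt n\,(\log n)^{O(1)}$. We know of no published randomized lower bound above
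that value, even for simultaneous protocols.

We do not obtain a new bound for disjointness itself, although it differs from
our function only in the width. Disjointness is a subfunction of $\TRIBES_{n,3}$,
and $\TRIBES_{n,w}$ reduces to disjointness on $3^wn$ elements. Our bound for
width $o(\log n)$ would therefore give a bound of the same kind for disjointness.

The proof follows Razborov \cite{raz} and Sherstov \cite{she} in converting a
protocol of cost $c$ into a bounded polynomial. Their conversions give degree
$O(c)$, and ours gives degree $c^{1-\Omega(1)}$. After each message, the speaker
splits her part of the transcript into pseudorandom pieces, at the price of
fixing some number $D$ of coordinates. We show that in a pseudorandom piece,
whatever the next speaker learns is described by a shallow decision tree and a
polynomial of degree $\Delta$ much smaller than $c$. Conditioning on the fixed
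coordinates distorts the probabilities, and we undo the distortion with a
polynomial factor of degree about $\sqrt{D\Delta}$. We make earlier messages much
more pseudorandom than later ones, which keeps this degree below $c$.

Several ingredients come from earlier work. Bounding subgraph counts by densities
on rectangles, and using high moments to remove one player, are ideas of
\cite{km,klm}, also used in \cite{kl,wwy}. The greedy decomposition of a graph
into dense regular pieces is from \cite{afklm}. Fixing coordinates to restore
blockwise min-entropy is from the lifting theorems of \cite{glmwz,gpw}. The new
steps are the decision tree of Lemma~\ref{lemma.view}, which rests on
Theorem~\ref{thm.product}, and the round-by-round correction in
Section~\ref{sec.app}.

\section{Preliminaries and notation}
\paragraph{Communication complexity}
The input is a triple $(x,y,z)$. Alice sees $(y,z)$, Bob sees $(x,z)$, and Charlie
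sees $(x,y)$. In each \emph{round} one player broadcasts one message. The
transcript determines where a message ends, who speaks next, and the output. The
cost of a protocol is the maximum total length of its messages. We write
$R^{(r)}(f)$ for the least cost of a public-coin protocol that has at most $r$
rounds and computes $f$ with error at most $1/3$. A step in which all players
speak simultaneously counts as three rounds.

\paragraph{The inner function}
Logarithms are in base 2. Throughout, $m$ is a sufficiently large power of two,
$\ell=60\log m$, $\Lambda=\{0,1\}^\ell$, and $L=2^\ell$. For $u,v,s\in\Lambda$ let
\[g(u,v,s)=(-1)^{u_1+v_1+s_1+\sum_{t=2}^\ell u_tv_ts_t}.\]
This is a balanced version of generalized inner product, symmetric in its three
arguments. The \emph{norm} of a kernel $\Gamma(u,v)$ is the norm of the operator
$f\mapsto\E_v[\Gamma(\cdot,v)f(v)]$ on $L^2$ of the uniform distribution. Let
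$N(s,s')$ be the norm of $g(\cdot,\cdot,s)\,g(\cdot,\cdot,s')$.
\begin{fact}\label{fact.gadget}
For all $u,v$ we have $\E_s[g(u,v,s)]=0$. Moreover,
$\E_{s,s'}[N(s,s')^2]\le m^{-24}$.
\end{fact}
\begin{proof}
For the first claim, flip $s_1$. For the second, the kernel is, up to sign, a
tensor product. It has one Hadamard factor of norm $2^{-1/2}$ for each $t\ge2$
with $s_t\ne s'_t$, and its other factors are the constant 1. The expectation is
thus $(3/4)^{\ell-1}\le m^{-24}$.
\end{proof}

\paragraph{Inputs and distributions}
For $x,y,z\in\Lambda^m$ and $i\in[m]$, write $g_i=g(x_i,y_i,z_i)$, and let
$g_S=\prod_{i\in S}g_i$. Block $i$ is \emph{good} if $g_i=1$ and \emph{bad}
otherwise. The function $\ALL_m$ equals 1 when all blocks are good, and 0
otherwise. For $\rho\in[0,1]$ let
\[\mu_\rho(x,y,z)=L^{-3m}\prod_{i=1}^m\bigl(1+(1-2\rho)g_i\bigr).\]
Under $\mu_\rho$ the blocks are independent, and each is bad with probability $\rho$.

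\paragraph{Spread measures and regular functions}
Let $V\subseteq[m]$. We write $dx,dy,dz$ for nonnegative measures on $\Lambda^V$,
and $\vol$ for the measure of a set under one of them or under a product of two.
A \emph{rectangle} is a product of two sets.
\begin{dfn}
A measure $dx$ is \emph{$\eta$-spread} if for all $T\subseteq V$ and $s\in\Lambda^T$,
\[\vol\{x:x_T=s\}\le(2^\eta/L)^{|T|}.\]
A function $\alpha(y,z)\ge0$ is \emph{$\eta$-regular} if for every rectangle $R$,
\[\iint_R\alpha\,dy\,dz\le\vol(R)^{1-\eta}.\]
\end{dfn}
Taking $T=\emptyset$ shows that a spread measure has total mass at most 1. All our
measures will be spread, so both conditions become weaker as $\eta$ grows.

\paragraph{Polynomials}
We need Markov's inequality, as used in \cite{ns}, and the approximation of
monomials due to Newman and Rivlin \cite{nr} (see \cite[Chapter~3]{sv}).
\begin{fact}\label{fact.markov}
A real polynomial $G$ of degree $d$ satisfies
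$\max_{[0,1]}|G'|\le2d^2\max_{[0,1]}|G|$.
\end{fact}
\begin{fact}\label{fact.monomial}
For every integer $D\ge1$ and every $\delta\in(0,1)$, some polynomial of degree at
most $\lceil\sqrt{2D\ln(2/\delta)}\,\rceil$ is within $\delta$ of $t^D$ for all
$t\in[-1,1]$.
\end{fact}

\section{An upper bound on products of Fourier coefficients}\label{sec.product}
We first show that a regular function does not contain too many copies of a
complete bipartite graph.
\begin{lemma}\label{lemma.count}
Let $dy,dz$ have mass at most 1, and let $\alpha\le2^K$ be $\eta$-regular, where
$K\ge0$ and $0<\eta<1$. Let $f_1,\dots,f_a,f'_1,\dots,f'_b$ take values in
$[0,W]$, where $W\ge1$. Then, integrating over all the variables $y^i$ and $z^j$,
\begin{multline*}
\int\prod_if_i(y^i)\prod_jf'_j(z^j)\prod_{i,j}\alpha(y^i,z^j)\\
\le\bigl(2^{Kab}W^{a+b}\bigr)^{\eta ab}
\max\Bigl\{1,\ \prod_i\int f_i\,dy\,\prod_j\int f'_j\,dz\Bigr\}.
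\end{multline*}
\end{lemma}
\begin{proof}
Let $B=2^{Kab}W^{a+b}$. Suppose that $f,f'\ge0$ and $f(y)f'(z)\le B$ everywhere.
Using level sets, we can write $f(y)f'(z)/B$ as an average of indicators of
rectangles. Regularity and concavity then give
\[\iint\alpha ff'\le B^\eta\Bigl(\iint ff'\Bigr)^{1-\eta}.\]
Now delete the $ab$ factors $\alpha(y^i,z^j)$ one at a time. Let $J$ and $J'$ be
the integrals before and after a deletion. When all variables other than
$y^i,z^j$ are fixed, the integrand of $J'$ has the form $f(y^i)f'(z^j)$ and is at
most $B$. Apply the last inequality, and then H\"older's inequality in the other
variables. This gives $J\le B^\eta(J')^{1-\eta}$, so
$\max\{1,J\}\le B^\eta\max\{1,J'\}$. The lemma follows after $ab$ deletions.
\end{proof}

For the rest of this section, and in Lemma~\ref{lemma.view}, we assume the following.
\begin{itemize}
\item The measures $dx,dy$ on $\Lambda^V$ are $1$-spread, and $dz$ is $\eta$-spread.
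\item The functions $\alpha(y,z)$ and $\beta(x,z)$ are $\eta$-regular and at most $2^K$.
\item The integers $K,\Delta\ge1$ and $p\ge2$ satisfy
\begin{equation}\label{eq.param}
100\,\ell\eta p^2\le1\qquad\text{and}\qquad(p-1)\Delta\ge K.
\end{equation}
\end{itemize}
For $H\subseteq V$ and a string $s$, let $e_{H,s}(z)=L^{|H|}\one[z_H=s_H]$. For
$S\subseteq V\setminus H$ define
\[\phi_{H,S}(x,y,s)=\int\alpha(y,z)\,\beta(x,z)\,g_S(x,y,z)\,e_{H,s}(z)\,dz.\]
One may think of this as a Fourier coefficient of Charlie's knowledge of the signs
$g_i$, once he has been told that $z_H=s_H$. Each coefficient may be large for
some pairs $(x,y)$. The next theorem shows that coefficients of disjoint sets are
large together far more rarely.

\begin{thm}\label{thm.product}
Let $1\le q\le p$, and let $H_1,S_1,\dots,H_q,S_q$ be subsets of a set $U\subseteq V$.
Suppose that $H_j\cap S_j=\emptyset$ for every $j$, and that the sets $S_j$, which may
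be empty, are pairwise disjoint. Put $\sigma=\sum_j|S_j|$. Then for every $s\in\Lambda^V$,
\[\iint\prod_{j=1}^q|\phi_{H_j,S_j}(x,y,s)|\,dx\,dy\le2^{K+2|U|}\,m^{-6\sigma}.\]
\end{thm}
\begin{proof}
By the Cauchy--Schwarz inequality, the left-hand side is at most $\sqrt J$, where
$J=\iint\prod_j\phi_{H_j,S_j}^2\,dx\,dy$. Expand the squares using the variables
$\bz=(z^1,\bar z^1,\dots,z^q,\bar z^q)$, with the measure
\[d\bz=\prod_je_{H_j,s}(z^j)\,e_{H_j,s}(\bar z^j)\,dz^j\,d\bar z^j.\]
For $u,v\in\Lambda^U$ let
\begin{align*}
A_\bz(v)&=\int e_{U,v}(y)\prod_j\alpha(y,z^j)\,\alpha(y,\bar z^j)\,dy,\\
B_\bz(u)&=\int e_{U,u}(x)\prod_j\beta(x,z^j)\,\beta(x,\bar z^j)\,dx,\\
\Gamma_\bz(u,v)&=\prod_j\prod_{i\in S_j}g(u_i,v_i,z^j_i)\,g(u_i,v_i,\bar z^j_i).
\end{align*}
Then $J=\int\E_{u,v}[B_\bz(u)\Gamma_\bz(u,v)A_\bz(v)]\,d\bz$, with $u,v$ uniform. By
H\"older's inequality,
\begin{equation}\label{eq.holder}
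J\le\Bigl(\int\|A_\bz\|_2^4\,d\bz\Bigr)^{1/4}\Bigl(\int\|B_\bz\|_2^4\,d\bz\Bigr)^{1/4}
\Bigl(\int\|\Gamma_\bz\|^2\,d\bz\Bigr)^{1/2}.
\end{equation}

The sets $S_j$ are disjoint, so $\Gamma_\bz$ is a tensor product with norm
$\prod_j\prod_{i\in S_j}N(z^j_i,\bar z^j_i)$. The measure $e_{H_j,s}\,dz$ gives each
value of $z_{S_j}$ mass at most $2^{\eta|U|}L^{-|S_j|}$. By Fact~\ref{fact.gadget},
\[\int\|\Gamma_\bz\|^2\,d\bz\le2^{2q\eta|U|}m^{-24\sigma}\le2^{|U|}m^{-24\sigma}.\]

Next, $\int\|A_\bz\|_2^4\,d\bz\le\max_v\int A_\bz(v)^4\,d\bz$. The last integral is
the one in Lemma~\ref{lemma.count}, with $a=4$, $b=2q$ and $W=L^{|U|}$. The four
functions of $y$ have integral at most $2^{|U|}$, and the $2q$ functions of $z$
have integral at most $2^{\eta|U|}$. Its logarithm is therefore at most
\[8q\eta\bigl(8qK+(4+2q)\ell|U|\bigr)+4|U|+2q\eta|U|\le K+5|U|,\]
by (\ref{eq.param}). The same bound holds for $B_\bz$. Substituting in
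(\ref{eq.holder}) gives $J\le2^{K+3|U|}m^{-12\sigma}$, which suffices.
\end{proof}

\section{Properties of regular cylinder intersections}
\paragraph{What one player can learn}
In the next lemma Charlie's set $C$ is arbitrary. The factor lost in part~(1) is
$m^{O(\Delta)}$, which will be much smaller than the bound $2^K$ on $\alpha$ and $\beta$.
\begin{lemma}\label{lemma.view}
Under the assumptions of Section~\ref{sec.product}, let $C$ be a set of pairs $(x,y)$, and let
\[P(\rho)=\iint_C\int\alpha\beta\prod_{i\in V}\bigl(1+(1-2\rho)g_i\bigr)\,dz\,dx\,dy.\]
\begin{enumerate}
\item For all $\rho\in[0,1]$, $P(\rho)\le m^{6\Delta}\vol(C)+m^{-K}$.
\item There is a function $P^*$ on $[0,1]$ with $P^*(0)\ge P(0)-m^{-K}$ and
\[0\le P^*(\rho)\le m^{6\Delta}\vol(C),\qquad(1-\rho)^KP^*(\rho)\le P(\rho).\]
Uniformly on $[0,1]$, it is within $2m^{-\Delta}\vol(C)$ of a polynomial of degree less than $\Delta$.
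\end{enumerate}
\end{lemma}
\begin{proof}
For each pair $(x,y)$ we define a decision tree that reads blocks of a string
$s\in\Lambda^V$. Let $H$ be the set of blocks read so far, initially empty. As long as
$|H|<K$ and some $S\subseteq V\setminus H$ satisfies
\[|S|\ge\Delta\qquad\text{and}\qquad|\phi_{H,S}(x,y,s)|>m^{-2|S|},\]
the tree takes the first such $S$ in a fixed order, reads $s_S$, and adds $S$ to $H$.
The choice of $S$ depends only on blocks already read. By (\ref{eq.param}), the tree
selects at most $p-1$ sets.

From now on $H=H(x,y,s)$ is the final set. Put
\[\omega_\rho=\prod_{i\in H}\bigl(1+(1-2\rho)g(x_i,y_i,s_i)\bigr),\qquad
h_\rho=\sum_{S\subseteq V\setminus H}(1-2\rho)^{|S|}\phi_{H,S}(x,y,s).\]
Both are nonnegative, since $h_\rho$ is the integral of
$\alpha\beta\,e_{H,s}\prod_{i\in V\setminus H}(1+(1-2\rho)g_i)$. The leaves partition
$\Lambda^V$, and a uniform $s$ reaches a given leaf with probability $L^{-|H|}$. Hence
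\begin{equation}\label{eq.tree}
P(\rho)=\iint_C\E_s[\omega_\rho h_\rho]\,dx\,dy.
\end{equation}
By Fact~\ref{fact.gadget}, each factor of $\omega_\rho$ has mean 1 given the blocks
read before it. Thus $\E_s[\omega_\rho]=1$ for all $x,y,\rho$.

Call $(x,y,s)$ \emph{tame} if $|H|<K$ and $\phi_{H,\emptyset}(x,y,s)\le m^{4\Delta}$.
On a tame triple, the tree stopped because no set $S$ qualified. The terms of $h_\rho$
with $|S|\ge\Delta$ then have total absolute value at most
$\sum_{j\ge\Delta}m^jm^{-2j}\le2m^{-\Delta}$. There are at most $m^\Delta$ other terms,
and each is at most $\phi_{H,\emptyset}$ in absolute value. So $h_\rho\le m^{6\Delta}$,
and $h_\rho$ is within $2m^{-\Delta}$ of a polynomial in $\rho$ of degree less than $\Delta$.

We claim that the other triples contribute at most $m^{-K}$ to (\ref{eq.tree}).
For them we use the bound $\omega_\rho h_\rho\le2^{|H|}\sum_S|\phi_{H,S}|$.

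Suppose first that $|H|\ge K$. Fix the sequence $S_1,\dots,S_q$ of selected sets, and
let $H_j=S_1\cup\dots\cup S_{j-1}$. The indicator of the event that the tree selects
this sequence is at most $m^{2|H|}\prod_j|\phi_{H_j,S_j}|$. Apply
Theorem~\ref{thm.product} to these $q$ factors together with $\phi_{H,S}$, taking
$U=H\cup S$. The sequence contributes at most
\[2^{|H|}m^{2|H|}\sum_S2^{K+2|H|+2|S|}m^{-6|H|-6|S|}\le2^{K+1}(8/m^4)^{|H|}.\]
There are at most $(2m)^j$ sequences with $|H|=j$. The total is thus at most
$2^{K+1}\sum_{j\ge K}(16/m^3)^j\le m^{-K}/2$.

Suppose next that $|H|<K$ and $\phi_{H,\emptyset}>m^{4\Delta}$. For a fixed $H$, the
indicator of this event is at most $m^{-4K}\phi_{H,\emptyset}^{\,p-1}$, by
(\ref{eq.param}). Apply Theorem~\ref{thm.product} to these $p-1$ factors together
with $\phi_{H,S}$. The set $H$ contributes at most $2^{K+1}8^Km^{-4K}$. There are at
most $m^K$ such sets, so the total is again at most $m^{-K}/2$. This proves the
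claim, and with it part~(1).

For part~(2), let
\[P^*(\rho)=\iint_C\E_s\bigl[\one_{\rm tame}\,\omega_0\,h_\rho\bigr]\,dx\,dy.\]
On tame triples $\omega_\rho\ge(1-\rho)^{|H|}\omega_0\ge(1-\rho)^K\omega_0$, so
$(1-\rho)^KP^*\le P$. The claim gives $P^*(0)\ge P(0)-m^{-K}$. The remaining
assertions follow from $\E_s[\omega_0]=1$ and the properties of $h_\rho$ on tame triples.
\end{proof}

\paragraph{Restoring regularity}
A message may destroy the regularity of the speaker's function. The next lemma
recovers it on a rectangle, and keeps the two measures spread as well.
\begin{lemma}\label{lemma.restore}
Let $dx,dy$ be $\eta$-spread, let $0<4\eta\le\theta\le1/2$, and let $D\ge2k/\theta^2$.
Let $E$ be a set of pairs with $\vol(E)\ge2^{-k}$. There are a set $T\subseteq V$ and
a rectangle $R=X'\times Y'$, on which $x_T$ and $y_T$ are constant, such that the
following hold.
\begin{enumerate}
\item $|T|\le D$, $\vol(R)\ge L^{-3D}$, and $\delta:=\vol(E\cap R)/\vol(R)\ge2^{-k}$.
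\item The measures $dx/(4\vol(X'))$ on $X'$ and $dy/(4\vol(Y'))$ on $Y'$ are
$\theta$-spread, as measures on $\Lambda^{V\setminus T}$.
\item The function $\one_{E\cap R}/\delta$ is $\theta$-regular with respect to these measures.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta=L^2/2^\theta$. Consider the pairs $(R,T)$ in which $R$ is a nonempty
rectangle in the support of $dx\,dy$ and $x_T,y_T$ are constant on $R$. Choose one that maximizes
\[\Phi(R,T)=\frac{\vol(E\cap R)}{\vol(R)}\cdot\bigl(\vol(R)\,\Theta^{|T|}\bigr)^\theta.\]
The whole support with $T=\emptyset$ shows that the maximum is at least $2^{-k}$.
Since the measures are $\eta$-spread,
$\vol(R)\,\Theta^{|T|}\le2^{(2\eta-\theta)|T|}\le2^{-\theta|T|/2}$. It follows that
$\delta\ge2^{-k}$, that $|T|\le2k/\theta^2$, and that
$\vol(R)\ge2^{-k/\theta}L^{-2|T|}\ge L^{-3D}$. This is~(1).

For any rectangle $R'\subseteq R$, maximality gives
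\begin{equation}\label{eq.max}
\frac{\vol(E\cap R')}{\vol(E\cap R)}\le\Bigl(\frac{\vol(R')}{\vol(R)}\Bigr)^{1-\theta}.
\end{equation}
If $R'$ has measure $t$ under the new measures, then the integral of
$\one_{E\cap R}/\delta$ over $R'$ is at most $(16t)^{1-\theta}/16\le t^{1-\theta}$.
This is~(3).

For (2), fix $S\subseteq V\setminus T$. Let $a_u$ be the fraction of $X'$, by measure,
on which $x_S=u$. Let $b_v$ be the fraction of $Y'$ on which $y_S=v$, and let
$\tau_u$ be the fraction of $E\cap R$ on which $x_S=u$. Deleting from $X'$ the strings
with $x_S=u$ and using (\ref{eq.max}), we get
\[1-\tau_u\le(1-a_u)^{1-\theta}\le1-(1-\theta)a_u.\]
On the other hand, we may fix $x_S=u$ and $y_S=v$ and add $S$ to $T$. Using
maximality and summing over $v$, we get
\[\tau_u\le\Theta^{-\theta|S|}\sum_v(a_ub_v)^{1-\theta}\le a_u^{1-\theta}(L/\Theta)^{\theta|S|}.\]
Together these give
$a_u\le(1-\theta)^{-1/\theta}(2^\theta/L)^{|S|}\le4(2^\theta/L)^{|S|}$. The argument
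for $Y'$ is the same.
\end{proof}

\paragraph{NOF protocols and cells}
The inputs that produce a given transcript form a cylinder intersection. We will
cover most of it by regular cylinder intersections of the following kind.
\begin{dfn}
An \emph{$(\eta,k)$-cell} consists of
\begin{itemize}
\item a set $V\subseteq[m]$ of free blocks, and a value for each of the other blocks that makes it good;
\item sets $X,Y,Z\subseteq\Lambda^V$ and $\eta$-spread measures $dx,dy,dz$, each a
positive constant times the counting measure on the corresponding set;
\item sets $A\subseteq Y\times Z$, $B\subseteq X\times Z$, $C\subseteq X\times Y$ and
$\eta$-regular functions $\alpha=\bar\alpha\one_A$, $\beta=\bar\beta\one_B$,
$\gamma=\bar\gamma\one_C$, with constants $\bar\alpha,\bar\beta,\bar\gamma\in(0,2^k]$.
\end{itemize}
We identify the cell with the set $\pi$ of inputs that have the given values outside
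$V$ and whose three pairs, restricted to $V$, lie in $A$, $B$, $C$. Its \emph{weight}
$M_\pi$ is $2^{m-|V|}L^{-3m}$ divided by the product of the six constants. Its \emph{profile} is
\[P_\pi(\rho)=M_\pi\iiint\alpha\beta\gamma\prod_{i\in V}\bigl(1+(1-2\rho)g_i\bigr)\,dx\,dy\,dz.\]
\end{dfn}
Cells may be empty. The weight is chosen so that
\begin{equation}\label{eq.profile}
\mu_\rho(\pi)=(1-\rho)^{m-|V|}P_\pi(\rho).
\end{equation}
Thus the profile is the probability of the cell given that its fixed blocks are good.
Note also that $\bar\gamma\,\vol(C)\le1$, by regularity.

\begin{lemma}[One-round lemma]\label{lemma.round}
Let $\pi$ be an $(\eta,k)$-cell, on which one player sends a message that takes at
most $2^c$ values. Suppose that $K\ge k+3c$, that $\eta,K,p,\Delta$ satisfy
(\ref{eq.param}), that $0<4\eta\le\theta\le1/2$, and that $D\ge2K/\theta^2$. Then there
are disjoint $(\theta,k+3c)$-cells $\pi'\subseteq\pi$ with the following properties.
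\begin{enumerate}
\item The message is constant on each $\pi'$, and $\pi'$ fixes at most $D$ further blocks.
\item $\sum_{\pi'}M_{\pi'}\le16L^{9\eta D}M_\pi$.
\item $P_{\pi'}(\rho)\le2m^{6\Delta}M_{\pi'}$ for every $\pi'$ and every $\rho\in[0,1]$.
\item $\mu_0\bigl(\pi\setminus\bigcup\pi'\bigr)\le2m^{6\Delta}2^{-2c}M_\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry we may assume that Charlie speaks. Put $k'=k+3c$. The message splits $C$
into at most $2^c$ classes. From each class $E$ we repeatedly remove the set $E\cap R$
given by Lemma~\ref{lemma.restore} with parameter $k'$, until what remains has measure
less than $2^{-k'}$. The removed sets are disjoint.

Consider a removed set $E\cap R$, with its data $T,X',Y',\delta$. By
Fact~\ref{fact.gadget}, exactly $(L/2)^{|T|}$ values $s$ of $z_T$ make all blocks of
$T$ good. For each of them we form a cell $\pi'$ with free blocks $V\setminus T$ and
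sides $X'$, $Y'$ and $Z'=\{z\in Z:z_T=s\}$. On these sets we take
\begin{gather*}
dx'=\frac{dx}{4\vol(X')},\qquad dy'=\frac{dy}{4\vol(Y')},\qquad dz'=(L/2^\eta)^{|T|}dz,\\
\alpha'=L^{-4\eta D}\alpha,\qquad\beta'=L^{-4\eta D}\beta,\qquad\gamma'=\one_{E\cap R}/\delta.
\end{gather*}
By Lemma~\ref{lemma.restore}, $dx'$ and $dy'$ are $\theta$-spread, and $\gamma'$ is
$\theta$-regular and at most $2^{k'}$. The measure $dz'$ is still $\eta$-spread. On
$Y'\times Z'$ we have $dy'\,dz'=\lambda\,dy\,dz$ for a constant $\lambda\le L^{4D}$.
So on a rectangle of new measure $t$, the new integral of $\alpha$ is at most
$\lambda(t/\lambda)^{1-\eta}\le L^{4\eta D}t^{1-\eta}$. Hence $\alpha'$ is still
$\eta$-regular, and likewise $\beta'$. In particular $\pi'$ is a $(\theta,k')$-cell,
and (1) holds.

Comparing the constants of the two cells gives
\[M_{\pi'}=M_\pi\cdot2^{|T|}\cdot16\vol(R)\cdot(2^\eta/L)^{|T|}\cdot L^{8\eta D}\cdot\bar\gamma\delta.\]
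The sum over $s$ is at most $16L^{9\eta D}M_\pi\,\bar\gamma\,\vol(E\cap R)$. Summing
over the removed sets and using $\bar\gamma\,\vol(C)\le1$, we obtain~(2).

Since $dz',\alpha',\beta'$ retain the parameter $\eta$, Lemma~\ref{lemma.view} applies
in $\pi'$ with the given $\eta,K,p,\Delta$. The set $E\cap R$ has new measure $\delta/16$, so
\[P_{\pi'}(\rho)\le M_{\pi'}\,\delta^{-1}\bigl(m^{6\Delta}\delta+m^{-K}\bigr)\le2m^{6\Delta}M_{\pi'}.\]
This is (3).

Finally, suppose an input of $\pi$ lies in no new cell. Either it has a bad block,
and so has $\mu_0$-measure zero, or its pair $(x,y)$ was never removed. These pairs
have measure at most $2^{c-k'}$. By Lemma~\ref{lemma.view}, applied in $\pi$, the
corresponding inputs have $\mu_0$-measure at most
$M_\pi2^k(m^{6\Delta}2^{c-k'}+m^{-K})$. This implies~(4).
\end{proof}

\paragraph{Remark}
The bound in (3) depends on the old parameter $\eta$, while the number $D$ of newly
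fixed blocks depends on the new parameter $\theta$. We gain over the discrepancy
method by taking $\eta$ much smaller than $\theta$.

\section{An application}\label{sec.app}
We now prove the lower bound for $\ALL_m$, and then deduce the one for Tribes.
\begin{thm}\label{thm.all}
For all sufficiently large $m$ and all $1\le r\le\frac14\log\log m$,
\[R^{(r)}(\ALL_m)\ge m^{1/2+5^{-r-1}}.\]
This holds even under the promise that at most one block is bad.
\end{thm}
\begin{proof}
Suppose there is an $r$-round protocol of cost at most $c=\lfloor m^{1/2+5^{-r-1}}\rfloor$.
Adding empty messages, we may assume that it always has exactly $r$ rounds. Let
$a(\rho)$ be its acceptance probability under $\mu_\rho$, and let $\rho_0=1/(10m)$.
Under $\mu_{\rho_0}$, exactly one block is bad with probability at least $0.09$, and
more than one is bad with probability at most $0.005$. Hence
\begin{equation}\label{eq.gap}
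a(0)-a(\rho_0)\ge0.09/3-0.005=1/40.
\end{equation}
Fix the coins so that (\ref{eq.gap}) still holds.

\medskip\noindent\emph{Parameters.}
Let $K=3rc$, and for $0\le i\le r$ let
\[\eta_i=m^{-5^{-i}},\qquad p_i=\bigl\lfloor(100\,\ell\eta_i)^{-1/2}\bigr\rfloor,\qquad
\Delta_i=\Bigl\lceil\frac K{p_i-1}\Bigr\rceil.\]
Let $D_i=\lceil2K/\eta_i^2\rceil$ for $1\le i\le r$, and let $D_{r+1}=K$. We use
$\widetilde O$ to hide fixed powers of $\log m$. In our range of $r$ we have
$2^r\le\log m$, and $1/\eta_r$ grows faster than every fixed power of $\log m$. Since
$K\sqrt{\eta_0}\ge1$,
\[K\sqrt{\eta_i}\le\Delta_i=\widetilde O(K\sqrt{\eta_i}).\]
In particular $\Delta_0<\dots<\Delta_r=o(c/\log m)$. From $\eta_{i-1}=\eta_i^5$ we get
\begin{equation}\label{eq.sizes}
\ell\eta_{i-1}D_i=o(\Delta_{i-1})\quad(i\le r),\qquad
D_i\Delta_{i-1}=\widetilde O\bigl(K^2\sqrt{\eta_r}\bigr)\quad(i\le r+1).
\end{equation}
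Also $\sum_iD_i=\widetilde O(m^{1/2+1/25+2/5})=o(m)$.

\medskip\noindent\emph{Following the protocol.}
The set of all inputs, with uniform probability measures and $\alpha=\beta=\gamma=1$,
is an $(\eta_0,0)$-cell of weight 1. In round $i$ we apply Lemma~\ref{lemma.round} to
each current cell, with
\[(\eta,p,\Delta)=(\eta_{i-1},p_{i-1},\Delta_{i-1}),\qquad\theta=\eta_i,\qquad D=D_i.\]
After round $i$ we have disjoint $(\eta_i,3ic)$-cells, on each of which the first $i$
messages are constant. Let $W_i$ be the sum of their weights, and $F_i$ the sum of
their profiles. Thus $F_0=1$. Part~(2) of the lemma and (\ref{eq.sizes}) give
\[\log W_i\le\sum_{j\le i}(4+9\ell\eta_{j-1}D_j)\le\Delta_{i-1}\log m.\]
Parts (1) and (3), together with (\ref{eq.profile}), then show that on $[0,1]$,
\begin{equation}\label{eq.two}
0\le F_i(\rho)\le m^{8\Delta_{i-1}}\qquad\text{and}\qquad(1-\rho)^{D_i}F_i(\rho)\le F_{i-1}(\rho).
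\end{equation}
By part~(4), the total $\mu_0$-measure lost is at most $r\,m^{8\Delta_r}2^{-2c}=o(1)$.

Now apply Lemma~\ref{lemma.view}(2), with parameters $\eta_r,K,p_r,\Delta_r$, to the
set $C$ of each final cell $\pi$ on which the protocol accepts. Let $F_{r+1}$ be the
sum of the resulting functions $M_\pi\bar\gamma P^*$. Since $\bar\gamma\,\vol(C)\le1$,
the inequalities (\ref{eq.two}) hold for $i=r+1$ as well. For the same reason,
$F_{r+1}$ is within $2m^{-\Delta_r}W_r\le2/m$ of a polynomial $Q$ of degree less than
$\Delta_r$. Moreover,
\begin{align*}
F_{r+1}(0)&\ge a(0)-o(1)-W_r2^Km^{-K}=a(0)-o(1),\\
F_{r+1}(\rho_0)&\le(1-\rho_0)^{-(D_1+\dots+D_{r+1})}a(\rho_0)=a(\rho_0)+o(1).
\end{align*}
Hence $Q(0)\ge a(0)-o(1)$ and $Q(\rho_0)\le a(\rho_0)+o(1)$.

\medskip\noindent\emph{Making the polynomial bounded.}
The polynomial $Q$ may be very large on $[0,1]$, so we correct it. For $1\le i\le r+1$,
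Fact~\ref{fact.monomial} gives a polynomial $u_i$ of degree
$\widetilde O(\sqrt{D_i\Delta_{i-1}})$ such that
\[|u_i(\rho)-(1-\rho)^{D_i}|\le m^{-8\Delta_{i-1}}\qquad\text{for all }\rho\in[0,1].\]
On this interval $|u_i|\le2$, and (\ref{eq.two}) gives $|u_i|F_i\le F_{i-1}+1$. By
induction, $|u_1\cdots u_i|F_i\le2^i$. Therefore the polynomial
\[G=Q\,u_1\cdots u_{r+1}\]
satisfies $|G|\le2^{r+2}$ on $[0,1]$.

At both $0$ and $\rho_0$, the product $u_1\cdots u_{r+1}$ is $1+o(1)$. So (\ref{eq.gap})
gives $G(0)-G(\rho_0)\ge1/40-o(1)$, and $|G'|\ge m/5$ at some point. By
Fact~\ref{fact.markov}, $\deg G=\Omega(\sqrt{m/\log m})$. On the other hand,
(\ref{eq.sizes}) gives
\[\deg G=\widetilde O\bigl(K\eta_r^{1/4}\bigr)=\widetilde O\bigl(\sqrt m\,\eta_r^{1/20}\bigr).\]
These two bounds are incompatible for large $m$.
\end{proof}

In particular, a protocol for $\ALL_m$ of cost $\sqrt m\,(\log m)^{O(1)}$ needs
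$\Omega(\log\log m)$ rounds.

\begin{thm}\label{thm.tribes}
For every $r\ge1$ there is a constant $C_r$ such that, for all sufficiently large $n$
and all $w\ge C_r\log n$,
\[R^{(r)}(\TRIBES_{n,w})\ge n^{1/2+5^{-r-2}}.\]
\end{thm}
\begin{proof}
Choose an integer $b$ with $(1/2+5^{-r-1})/(1+60/b)>1/2+5^{-r-2}$. Let $m$ be the
largest power of two with $m^{1+60/b}\le n$. We reduce $\ALL_m$ to Tribes.

Split the $\ell$ positions of a block into $t=\lceil\ell/b\rceil$ groups of size at
most $b$. The value of $g$ is a product of $t$ signs, one for each group. So the block
is good if and only if, for every $\sigma\in\{-1,1\}^t$ with product $-1$, some group
$j$ has sign different from $\sigma_j$.

The statement that group $j$ has sign different from $\sigma_j$ is a disjunction over
at most $8^b$ assignments to that group. Each assignment is tested by the conjunction
of a function of $x$, a function of $y$ and a function of $z$. Thus $\ALL_m$ is an
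instance of Tribes with $m2^{t-1}\le m^{1+60/b}\le n$ clauses, each of width at most
$8^bt\le60\cdot8^b\log n$. Take $C_r=60\cdot8^b$, and pad with true clauses and false terms.

Each new forehead is a function of the corresponding old one, so the reduction uses no
communication. Since $m>\frac12n^{1/(1+60/b)}$, the bound follows from
Theorem~\ref{thm.all} and the choice of $b$.
\end{proof}

\section{Difficulties in extending the bound to disjointness}
The problem raised in \cite{llsw}, the randomized NOF complexity of disjointness,
remains open. Our argument falls short of it in two places.

The first is the width. The proof of Lemma~\ref{lemma.view} sums over all sets that
the decision tree might select, and pays a factor of about $m$ for each selected block.
This is affordable because the bound in Fact~\ref{fact.gadget} is a negative power of
$m$. With an inner function of constant size, a pair of messages can bias every block
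slightly, and the union bound fails. It would be enough to reduce the width in
Theorem~\ref{thm.tribes} to a sufficiently small multiple of $\log n$, since a clause
of width $w$ is false exactly when one of $3^w$ conjunctions holds.

The second is the number of rounds. The correcting polynomial for round $i$ has degree
about $\sqrt{D_i\Delta_{i-1}}$, and this is below the communication cost only because
$\eta_{i-1}$ is much smaller than $\eta_i$. With the same parameter in every round we
would have $D_i\Delta_{i-1}\ge K^2$, and there would be no gain over discrepancy. To
handle unrestricted interaction along these lines, one needs a better bound on the
distortion caused by fixing a set of blocks that the protocol itself helps to choose.

\end{document}
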